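\documentclass[10pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[teo]{Definition}
\newtheorem{re}[teo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Large data scattering for the energy-critical $k$-dgBO]{Large data global regularity and scattering for the defocusing $k$-dispersion generalized Benjamin-Ono equation down to the energy-critical dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

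\begin{document}

\begin{abstract}
We consider the defocusing $k$-dispersion generalized Benjamin-Ono equation in the weakly dispersive, quasilinear regime $\alpha<1$. For every even $k\geq6$ and every $\frac{k}{k+2}\leq\alpha<1$, we show that all data in $H^s$, $s\geq2$, generate global solutions that scatter in $H^s$. This includes the energy-critical endpoint $\alpha=\frac k{k+2}$, where we obtain a spacetime bound depending only on the energy. The proof rests on a frequency-localized form of Tao's monotonicity formula and on a pigeonhole argument over scales. It uses neither perturbation theory nor concentration-compactness.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns real-valued solutions of the defocusing $k$-dispersion generalized Benjamin-Ono equation, also called the generalized fractional KdV equation,
\begin{equation}\label{DGBO}
\partial_tu+D^\alpha\partial_xu+\partial_x(u^{k+1})=0,\qquad (t,x)\in\R\times\R. \tag{k-dgBO}
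\end{equation}
Here $k$ is a positive even integer and $D^\alpha$ is the Fourier multiplier with symbol $|\xi|^\alpha$. As $\alpha$ decreases from $2$ to $0$, the family passes from the generalized KdV equation, through the generalized Benjamin-Ono equation at $\alpha=1$, to a scalar conservation law whose smooth solutions form shocks. The mass and the energy
\[
M[u]=\int u^2\,dx,\qquad E[u]=\frac12\int|D^{\frac\alpha2}u|^2\,dx+\frac1{k+2}\int u^{k+2}\,dx
\]
are conserved. The rescaling
\begin{equation}\label{scale}
u^{(N)}(t,x):=N^{-\frac\alpha k}u(N^{-1-\alpha}t,N^{-1}x)
\end{equation}
maps solutions to solutions and preserves the norm of $\dot H^{s_c}$, where $s_c:=\frac12-\frac\alpha k$. The equation is therefore energy-subcritical for $\alpha>\frac k{k+2}$, \emph{energy-critical} for $\alpha=\frac k{k+2}$, and energy-supercritical below this value.

For $1\leq\alpha\leq2$ the behavior of large solutions is well understood. Tao \cite{Tao} found that, for defocusing gKdV, the centers of mass and energy separate monotonically. Combined with the method of Kenig and Merle \cite{KM}, his formula gave large data scattering for gKdV, by Dodson \cite{Dodson} and by Farah, Linares, Pastor and Visciglia \cite{FLPV}. Kim and Kwon \cite{KK} treated $\alpha=1$. Recently Campos, Linares and Santos \cite{CLS} treated $1<\alpha\leq2$ in the energy space. All these problems are semilinear and energy-subcritical.

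The energy-critical exponent lies in the range $\alpha<1$. There the smoothing effect recovers only $\alpha$ of the one derivative in the nonlinearity, and the problem becomes quasilinear. For the quadratic equation, Linares, Pilod and Saut \cite{LPS} improved on the hyperbolic local theory, and Molinet, Pilod and Vento \cite{MPV} reached the energy space for $\alpha>\frac67$. For the cubic equation, Saut and Wang \cite{SW} described small localized solutions, and Klein, Saut and Wang \cite{KSW} studied large ones numerically. Ifrim and Tataru \cite{IT1,IT2} developed a global theory for small data in one dimension, which covers quasilinear Schr\"odinger flows. We know of no large data scattering theorem for \eqref{DGBO} with $\alpha<1$, and of no large data global existence theorem at the energy-critical exponent.

The question is whether dispersion prevents shocks, and forces scattering, throughout the range where the conserved quantities control the critical norm. Our main result answers it for $k\geq6$. We write $u_{>N}$ for the smooth projection of $u$ to frequencies above $N$.

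\begin{teo}\label{main}
Let $k\geq6$ be even, $\frac k{k+2}\leq\alpha<1$ and $s\geq2$. For every real $u_0\in H^s(\R)$, the solution $u$ of \eqref{DGBO} with $u(0)=u_0$ is global and bounded in $H^s$. Moreover, there are $u_0^\pm\in H^s(\R)$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{-tD^\alpha\partial_x}u_0^\pm\|_{H^s}=0.
\]
The solution obeys the scale-invariant bound
\begin{equation}\label{mainbound}
\sup_{N\in2^{\mathbb Z}}N^{2-\frac{2\alpha}k}\iint_{\R\times\R}|u_{>N}|^{k+2}\,dx\,dt\leq C(M[u_0]+E[u_0]).
\end{equation}
In the energy-critical case $\alpha=\frac k{k+2}$, the constant depends only on $k$ and $E[u_0]$.
\end{teo}

At the endpoint, this is a counterpart for \eqref{DGBO} of the theorems of Bourgain \cite{Bourgain} and of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} on the energy-critical Schr\"odinger equation. Their induction on energy, like the construction of a minimal counterexample in \cite{KM,CLS}, needs a stability theory at the critical regularity. None is available here, so we estimate a single smooth solution directly.

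The argument is built around the two-point function
\[
U(x,y)=h(x)D^\alpha h(y)-D^\alpha h(x)h(y),\qquad h=u_{>N},
\]
whose square is the quartic part of Tao's formula. Let $\Q_N$ be the integral of $U^2$, with a weight concentrated on $|x-y|\lesssim N^{-1}$. After the preliminaries of Sections \ref{sec2} and \ref{sec3}, we show in Section \ref{sec4} that these quantities control, \emph{at each fixed time}, the potential energy of $h$ and the bilinear interactions of $h$ with lower frequencies. They replace the Strichartz norms.

In Section \ref{sec5} we estimate the mass and energy exchanged across the frequency $N$. A very low frequency background acts on $h$ as a large transport term, which we keep in the fluxes. The remaining terms have a null structure, by parity. Section \ref{sec6} then gives a monotonicity formula for $h$.

These estimates have the following consequence, proved in Section \ref{sec7}. On any time interval, the \emph{lowest} frequency with appreciable interaction must carry a definite share of the critical norm at \emph{every} time of that interval. Subdividing the interval raises this frequency. Since the critical norm is bounded, the subdivision stops after a bounded number of steps. This gives \eqref{mainbound}, from which we deduce regularity and scattering.

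\begin{re}
Several ideas come from earlier work. The functional is that of Tao \cite{Tao}, in the interaction form of \cite{Dodson,KK,CLS}. The sign of $\int u^{k+1}D^\alpha u$ is used as in \cite{KK,CLS}. Localizing an interaction Morawetz estimate in frequency goes back to \cite{CKSTT}, and recursions over frequency scales on long time intervals to Dodson \cite{Dodson2}. The two-point positivity is modeled on Planchon and Vega \cite{PV}. Density-flux identities and the division of symbols vanishing on the diagonal are used as in \cite{IT1,IT2}. Counting scales at a common time of nested intervals is an idea from \cite{Bourgain,Tao2}.
\end{re}

\begin{re}
Theorem \ref{main} concerns regular data; we do not prove uniqueness in the energy space. The cases $k=2$ and $k=4$ are not covered, because Lemma \ref{GN} requires $k+2\geq8$.
\end{re}

\section{Notations and preliminaries}\label{sec2}
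From now on $k$ and $\alpha$ are as in Theorem \ref{main}; in particular $\alpha\geq\frac34$. We write
\[
L=D^\alpha,\qquad r=k+2,\qquad f(u)=u^{k+1},\qquad F(u)=u^r/r,
\]
and we fix the exponents
\begin{gather*}
\nu=\alpha-2s_c\in[0,1),\qquad s_1=s_c-\frac\nu{k-2}=\frac12-\frac{2\alpha-1}{k-2}>\frac14,\qquad\gamma=1+2s_c=2-\frac{2\alpha}k,\\
\beta=2-\frac\alpha k\in(\gamma,2),\qquad\delta=\frac1{4k^2},\qquad\sigma=\frac\alpha k-\delta>0.
\end{gather*}
Since $(k-2)\alpha/k\geq\frac12$, we have
\begin{equation}\label{expo}
(k-2)\sigma+\tfrac{1-\beta}2>0.
\end{equation}
The norm of $L^q(\R)$ is $\|\cdot\|_q$. We set $\tau_z\varphi=\varphi(\cdot-z)$ and $(\varphi_1\otimes\varphi_2)(x,y)=\varphi_1(x)\varphi_2(y)$. The positive frequency part of $\varphi$ is $\varphi_+$.

\begin{de}
Let $0\leq\chi\leq1$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $N\in2^{\mathbb Z}$ let
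\[
P_{\leq N}=\chi(D/N),\qquad P_{>N}=1-P_{\leq N},\qquad P_N=P_{\leq N}-P_{\leq N/2}.
\]
We write $u_N=P_Nu$, and similarly for the other projections. The letters $M,N,N'$ denote dyadic numbers, and $K$ is a fixed dyadic number with $K\geq100k$. With $\phi(x)=|x|^{-\alpha}\jb x^{-30}\in L^1$, we put
\[
u_M^*=M\phi(M\cdot)*|u_M|.
\]
Then $|D^a\partial_x^ju_M|\lesssim M^{a+j}u_M^*$.
\end{de}

We need a positive weight with compactly supported Fourier transform. The function $\theta_0(x)=\frac{2(x-\sin x)}{\pi x^3}$ has Fourier transform $(1-|\xi|)_+^2$. Hence $\theta(x):=\theta_0(x/5)^5$ is even and satisfies
\begin{equation}\label{theta}
\theta\sim\jb x^{-10},\qquad|\theta'|\lesssim\theta,\qquad\widehat\theta\geq0,\qquad\operatorname{supp}\widehat\theta\subset[-1,1].
\end{equation}
For $R\geq1$, let $\theta_R=\theta(\cdot/R)$ and let $\psi_R$ be its odd primitive. Then $|\psi_R|\lesssim R$ and
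\begin{equation}\label{slow}
|\theta_R'(x-z)|\lesssim R^{-1}\jb z^{10}\theta_R(x).
\end{equation}
For functions of two variables we define
\[
\|U\|_{(N)}^2=\iint\theta(N(x-y))|U(x,y)|^2\,dx\,dy .
\]

\begin{lem}\label{weight}
\begin{itemize}
\item[(a)] If $|\partial^jm(\xi_1,\xi_2)|\leq N^{-|j|}$ for $|j|\leq5$, then the multiplier with symbol $m$ is bounded for $\|\cdot\|_{(N)}$, uniformly in $N$.
\item[(b)] If the $x$-frequencies of $U$ are $O(M)$ and $M\gtrsim N$, then
\[
\|U(x,x-z)\|_{L^2_x}\lesssim M^{\frac12}\jb{Nz}^5\|U\|_{(N)}.
\]
\end{itemize}
\end{lem}
\begin{proof}
By duality it suffices to prove (a) for the weight $\jb{N(x-y)}^{10}$. For that weight it follows from Plancherel's theorem and the Leibniz rule. For (b), the frequency localization gives
\[
|U(x,y)|^2\lesssim\int M\jb{M(x-x')}^{-30}|U(x',y)|^2\,dx'.
\]
For $x=y+z$ the kernel is $\lesssim M\jb{Nz}^{10}\theta(N(x'-y))$. Integrating in $y$ gives (b).
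\end{proof}

\begin{lem}[Commutator estimate]\label{comm}
Let $R\geq8$, $\rho\in L^1$, $\Phi=\psi_R*\rho$ and $w=\Phi'=\theta_R*\rho$. If $\varphi\in H^2$ is real and has frequencies $|\xi|\geq\frac12$, then
\begin{equation}\label{comm1}
\big|[L\partial_x,\Phi]\varphi-(1+\alpha)wL\varphi\big|\lesssim R^{-1}(\theta_R*|\rho|)(\phi*|\varphi|).
\end{equation}
If in addition $\rho\geq0$, $\varphi$ has frequencies $|\xi|\leq2$, and $R$ exceeds a constant $R_0(\alpha)$, then
\begin{equation}\label{comm2}
\int\varphi\,[L\partial_x,\Phi]\varphi\sim\int w\varphi^2.
\end{equation}
\end{lem}
\begin{proof}
Let $\kappa$ and $\xi$ be the frequencies of $w$ and $\varphi$. As a bilinear operator in $(w,\varphi)$, the commutator has symbol
\[
(1+\alpha)\int_0^1|\xi+t\kappa|^\alpha\,dt=(1+\alpha)|\xi|^\alpha+\kappa\,m(\kappa,\xi).
\]
After a smooth cutoff to $|\kappa|\leq\frac14$ and $|\xi|\geq\frac38$, the function $m$ is smooth in $\kappa$ and is a symbol of order $\alpha-1<0$ in $\xi$. Its kernel is thus $O(\jb z^{-30}\phi(z'))$. It acts on $w'(x-z)\varphi(x-z')$, so \eqref{slow} gives \eqref{comm1}.

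For \eqref{comm2}, replace $L$ by a multiplier $\widetilde L$ whose symbol is smooth, comparable to $1$, constant for large $|\xi|$, and equal to $|\xi|^\alpha$ for $\frac12\leq|\xi|\leq2$. By \eqref{slow}, $\|[\widetilde L,\sqrt w]\varphi\|_2\lesssim R^{-1}\|\sqrt w\varphi\|_2$. Hence $\int w\varphi L\varphi\sim\int w\varphi^2$ for large $R$. The error in \eqref{comm1} contributes $O(R^{-1})\int w\varphi^2$.
\end{proof}

We also use two standard facts, valid for real $\varphi\in H^2$:
\begin{equation}\label{std}
\Big|\int\Phi\,\varphi L\varphi\Big|\lesssim\|\Phi\|_{W^{1,\infty}}\|\varphi\|_{H^{\frac\alpha2}}^2,\qquad f(\varphi)L\varphi\geq L(F(\varphi)).
\end{equation}
The first holds because multiplication by $\Phi$ is bounded on $L^2$ and on $H^1$, hence on $H^{\frac\alpha2}$. The second is the pointwise inequality of C\'ordoba and C\'ordoba \cite{CC}. It follows from the convexity of $F$ and the singular integral formula for $L$.

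\section{An overview of the local theory and of the scaling}\label{sec3}
The only well-posedness result we need is the classical one given by the energy method.

\begin{teo}[\cite{Saut,ABFS}]\label{lwp}
Let $s\geq2$ and $u_0\in H^s$. There is a unique maximal solution $u\in C(I;H^s)$ of \eqref{DGBO} with $u(0)=u_0$. It conserves $M$ and $E$, and $\|u(t)\|_{H^s}$ is unbounded near any finite endpoint of $I$.
\end{teo}

We fix such a solution and a number $A\geq M[u_0]+E[u_0]$. Implicit constants may depend on $k$, $\alpha$ and $A$. Note that $u\in C^1(I;L^2)\cap C(I;H^2)$, which justifies the identities below. The letter $J$ denotes a compact subinterval of $I$.

Two small dyadic constants enter the next definition. The first, $c_0\leq\frac1{4r}$, depends only on $k$ and $\alpha$, and is fixed in the proof of Proposition \ref{source}. The second, $\lambda\leq c_0/4$, also depends on $A$, and is fixed in the proof of Lemma \ref{transversal}.

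\begin{de}
Let $U_N=(L_y-L_x)(u_{>N}\otimes u_{>N})$. The \emph{interaction densities} are
\[
\Q_N(t)=\|U_N\|_{(N)}^2,\qquad\Q_N^*(t)=\Q_{\lambda N/2}+\sum_{M\leq\lambda N}\Big(\frac MN\Big)^\beta\|u_M\otimes Lu_{>c_0N}\|_{(M)}^2 .
\]
With $\mu_N=\min(N^\gamma,N^{\gamma-\nu})$, we set
\[
X_N(J)=\mu_N\int_J\Q_N\,dt,\qquad X_N^*(J)=\mu_N\int_J\Q_N^*\,dt .
\]
The share of the critical norm near the frequency $N$ is measured by
\[
y_N(t)=N^{2s_c}\|u_{>N}(t)\|_2^2,\qquad\eta_N(t)=\sup_{M\leq N}\Big(\frac MN\Big)^{2\delta}y_M(t),\qquad\eta_N(J)=\sup_{t\in J}\eta_N(t).
\]
\end{de}

\begin{lem}\label{basic}
There is an integer $C_0$ such that $X_{2N}(J)\leq C_0X_N(J)$. Moreover,
\begin{equation}\label{Xstar}
X_N^*(J)\lesssim\sum_{M\leq N}\Big(\frac MN\Big)^{\beta-\gamma}X_M(J),\qquad\sum_N\eta_N(t)\lesssim1.
\end{equation}
For fixed $u$ and $J$, we have $X_N(J)=O(N^\gamma)$ as $N\to0$.
\end{lem}
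\begin{proof}
We obtain $U_{2N}$ by applying $P_{>2N}$ to $U_N$ in both variables. Lemma \ref{weight}(a) then gives $\Q_{2N}\lesssim\Q_N$. If $N'\geq4M$, we obtain $u_M\otimes Lu_{>N'}$ from $U_{M/4}$ by applying the two projections and the multiplier $|\xi_2|^\alpha/(|\xi_2|^\alpha-|\xi_1|^\alpha)$. Hence
\begin{equation}\label{lowhigh}
\|u_M\otimes Lu_{>N'}\|_{(M)}^2\lesssim\Q_{M/4}\qquad(N'\geq4M).
\end{equation}
Since $\mu_N/\mu_M\leq(N/M)^\gamma$ for $M\leq N$, the first bound in \eqref{Xstar} follows. Next, $\sum\eta_N\lesssim\sum y_N\lesssim\|u\|_{\dot H^{s_c}}^2\lesssim1$, because $0<s_c\leq\frac\alpha2$. The last claim follows from $\Q_N\lesssim\|u\|_{H^\alpha}^4$.
\end{proof}

To work at the frequency $N$ we pass to \emph{the frame $N$}. This means that we replace $u$ by the solution $u^{(N)}$ of \eqref{scale}, still denoted by $u$, and write
\[
h=u_{>1},\qquad\ell=u_{\leq1},\qquad\Q=\Q_1,\qquad\Q_*=\Q_1^*,\qquad\Lambda=\max(1,N^{-\nu}).
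\]
We also write $\eta$ for the value of $\eta_N$ at the corresponding original time. In the frame $N$, the original quantities $y_N$, $X_N$ and $X_N^*$ become
\begin{equation}\label{dictionary}
\|h\|_2^2,\qquad\Lambda^{-1}\int\Q\,dt,\qquad\Lambda^{-1}\int\Q_*\,dt .
\end{equation}
Note that $\Q_M\lesssim\Q_*$ for $\lambda/2\leq M\lesssim1$. In the energy-critical case $\nu=0$ and $s_1=s_c$, so that $\Lambda=1$ throughout.

\begin{lem}\label{frame}
Let $b=(\eta/\Lambda)^{\frac1{k-2}}$. In the frame $N$ we have
\[
\|h\|_{H^{\frac\alpha2}}^2+\|u\|_r^r\lesssim\Lambda,\qquad\|h\|_{H^{s_1}}^{k-2}\lesssim\Lambda^{-1},\qquad M^{\frac12}\|u_M\|_2\lesssim bM^\sigma\quad(M\leq K^2).
\]
In particular $\|h\|_2+\|h\|_4\lesssim1$ and $\|\ell\|_{W^{1,\infty}}\lesssim b\lesssim\eta^{1/k}\lesssim1$.
\end{lem}
\begin{proof}
The rescaling multiplies the energy by $N^{-\nu}$ and the $\dot H^a$ norm by $N^{s_c-a}$. This gives the first bound, and also the second when $N\leq1$. When $N\geq1$, the second follows from $s_1\leq s_c$.

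For $M\leq K^2$, the definition of $\eta$ gives $M^{s_c}\|u_M\|_2\lesssim M^{-\delta}\eta^{1/2}$. The conservation laws give $M^{s_c}\|u_M\|_2\lesssim\min(1,N^{s_c})$. Take the geometric mean with weights $\vartheta=s_1/s_c$ and $1-\vartheta$. We get $M^{s_c}\|u_M\|_2\lesssim M^{-\delta}\eta^{\vartheta/2}\Lambda^{-1/(k-2)}$. Since $\frac\vartheta2\geq\frac14\geq\frac1{k-2}$ and $\eta\lesssim1$, the third bound follows.
\end{proof}

\section{The interaction density}\label{sec4}
All estimates in this section hold at a fixed time.

\subsection{A Gagliardo-Nirenberg inequality}
\begin{lem}\label{GN}
Let $q\geq8$ be even and $s(q)=\frac12-\frac{2\alpha-1}{q-4}$. Then
\begin{equation}\label{GN1}
\|u_M\|_q^q\lesssim M^{\frac q2-1-2\alpha}\|u_M\|_2^{q-4}\Q_{M/4},\qquad\|u_{>1}\|_q^q\lesssim\|u_{>1}\|_{\dot H^{s(q)}}^{q-4}\Q_1 .
\end{equation}
Consequently, in every frame,
\begin{equation}\label{GN2}
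\|h\|_r^r\lesssim\Lambda^{-1}\Q,\qquad\|h\|_8^4\lesssim\Lambda\Q^{\frac12}.
\end{equation}
\end{lem}
\begin{proof}
Let $h=u_{>1}$, and for $M\geq1$ let $h_M=P_Mh$ and $\varphi=(h_M)_+$. The function $(\partial_x+\partial_y)(\bar\varphi\otimes\varphi)$ is obtained from $U_1$ by a multiplier of size $M^{1-\alpha}$. Indeed, $(\xi_2-\xi_1)/(\xi_2^\alpha-\xi_1^\alpha)$ is smooth and homogeneous of degree $1-\alpha$ for $\xi_1,\xi_2>0$. Lemma \ref{weight} gives
\[
\|\partial_x|\varphi|^2\|_2^2\lesssim M^{3-2\alpha}\Q_1 .
\]
Apply the inequality $\|\rho\|_\infty^3\lesssim\|\rho\|_1\|\rho_x\|_2^2$ to $\rho=|\varphi|^2$. We find $\|h_M\|_\infty^6\lesssim M^{3-2\alpha}\|h_M\|_2^2\Q_1$. Using Bernstein's inequality on the remaining $q-8$ factors,
\begin{equation}\label{GN3}
\|h_M\|_q^q\leq\|h_M\|_2^2\|h_M\|_\infty^{q-2}\lesssim a_M^{q-4}\Q_1,\qquad a_M:=M^{s(q)}\|h_M\|_2 .
\end{equation}
Since $h_4=u_4$, the case $M=4$ and a dilation give the first bound in \eqref{GN1}.

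Let $n=q/2$. By the Littlewood-Paley inequality,
\[
\|h\|_q^q\lesssim\sum_{M_1\leq\dots\leq M_n}\int h_{M_1}^2\cdots h_{M_n}^2 .
\]
By H\"older's inequality and \eqref{GN3}, the terms with $M_n<8M_1$ contribute $O(\sum a_M^{q-4}\Q_1)$. If $M_n\geq8M_1$, we divide by $|\xi_2|^\alpha-|\xi_1|^\alpha$ and use Lemma \ref{weight} to get $\|h_{M_1}h_{M_n}\|_2^2\lesssim M_1M_n^{-2\alpha}\Q_1$. Placing the other factors in $L^\infty$ bounds such a term by
\[
M_1M_n^{-2\alpha}\,\Q_1\prod_{i=2}^{n-1}M_i^{1-2s(q)}a_{M_i}^2 .
\]
Sum over $M_1\leq M_2$ and $M_n\geq M_{n-1}$. Since $(n-2)(1-2s(q))=2\alpha-1$, the remaining powers of the $M_i$ have product at most $1$. The total is $O((\sum a_M^2)^{n-2}\Q_1)$, which proves \eqref{GN1}.

Finally, $s(r)=s_1$ and $s(8)=\frac34-\frac\alpha2\leq\frac\alpha2$. So \eqref{GN2} follows from Lemma \ref{frame}.
\end{proof}

\subsection{Bilinear estimates}
For the rest of this section, and in Sections \ref{sec5} and \ref{sec6}, we work in a fixed frame.

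\begin{lem}\label{bil}
Let $M\leq4K$, $2c_0\leq N'\leq4K$ and $\varphi\in\{u_{>N'},Lu_{>N'}\}$. Let $j\geq1$ be an integer. If $N'\geq4M$, or if $j\geq3$, then
\[
\|(u_M^*)^j\,\tau_z\varphi\|_2\lesssim\jb z^5(bM^\sigma)^{j-1}M^{\frac{1-\beta}2}\Q_*^{\frac12}.
\]
\end{lem}
\begin{proof}
By the inequalities of Jensen and Minkowski, it suffices to prove the bound with $u_M$ in place of $u_M^*$ and $\jb{Mz}$ in place of $\jb z$.

Let $M\leq\lambda$. Then $\varphi$ is the convolution of $Lu_{>c_0}$ with a rapidly decreasing finite measure. The claim follows from Lemma \ref{weight}(b), the definition of $\Q_*$, and the bound $\|u_M\|_\infty\lesssim bM^\sigma$.

Let $M>\lambda$, so that $M\sim1$. If $N'\geq4M$, we argue in the same way from \eqref{lowhigh}, whose proof also applies without the operator $L$. Otherwise write $u_{>N'}=u_{>4M}+\sum_{N'<M'\leq4M}u_{M'}$. The first term is treated as before. For the others we use H\"older's inequality and \eqref{GN1} with $q=2j+2\geq8$. This gives the bound $(b^{q-4}\Q_*)^{1/2}=b^{j-1}\Q_*^{1/2}$.
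\end{proof}

\begin{cor}\label{bil2}
Let $M$, $N'$ and $\varphi$ be as in Lemma \ref{bil}, and set
\[
d_{N'}=\sum_{M'\leq N'/4}M'u_{M'}^*,\qquad H=|h|+|u_{>K}| .
\]
Then
\begin{align}
\|u_{\leq M}^{k-1}\,\tau_z\varphi\|_2&\lesssim\jb z^5\eta\Lambda^{-1}\Q_*^{\frac12},\label{rest}\\
\|\ell_x^3\,\tau_z\varphi\|_2+\|d_{N'}\,\tau_z\varphi\|_2&\lesssim\jb z^5\Q_*^{\frac12},\label{der}\\
\int d_{N'}|u_{>N'}|\,H(|\ell|+H)^{k-1}&\lesssim\eta^{\frac1k}\Lambda^{-1}\Q_*\qquad\text{for }N'\in\{1,K\}.\label{crude}
\end{align}
Moreover, if $v=P_{>2c_0}u_{\leq4K}$ and $\tilde v=\tau_zu_{\leq4K}$, then
\begin{equation}\label{null}
\|v_{xx}\tilde v_x-v\tilde v_{xxx}\|_2\lesssim\jb z^5\Q_*^{\frac12}.
\end{equation}
\end{cor}
\begin{proof}
For any $\epsilon>0$ we have $|u_{\leq M}|^{k-1}\lesssim_\epsilon\sum_{M'\leq M}M'^{-\epsilon}(u_{M'}^*)^{k-1}$. So \eqref{rest} follows from Lemma \ref{bil} and \eqref{expo}. The bound \eqref{der} follows in the same way, the additional powers of $M'$ ensuring convergence.

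By H\"older's inequality, the left side of \eqref{crude} is at most a constant times
\[
\|d_{N'}u_{>N'}\|_2\|\ell^{k-1}H\|_2+\big(\|d_{N'}\|_\infty^{k-2}\|d_{N'}u_{>N'}\|_2^2\big)^{\frac1k}\big(\|H\|_r^r\big)^{1-\frac1k}.
\]
Since $\|d_{N'}\|_\infty\lesssim b$ and $\|H\|_r\lesssim\|h\|_r$, we conclude by \eqref{GN2}, \eqref{rest} and \eqref{der}.

In \eqref{null}, the part of $\tilde v$ coming from $u_{\leq\lambda}$ is handled by \eqref{der} with $N'=2c_0$. For the remaining part both frequencies are comparable to $1$. There $\xi_2(\xi_1^2-\xi_2^2)$ is a smooth multiple of $|\xi_2|^\alpha-|\xi_1|^\alpha$, so we may apply Lemma \ref{weight} to $U_{\lambda/2}$.
\end{proof}

\section{Frequency-localized conservation laws}\label{sec5}
\subsection{Densities and sources}
We expand the nonlinearity around $\ell$ and separate the term that is linear in $h$:
\begin{gather*}
V=f'(\ell)\geq0,\qquad g=f(u)-f(\ell)-Vh,\qquad G=F(u)-F(\ell)-f(\ell)h-\tfrac12Vh^2,\\
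S=P_{\leq1}f(u)-f(\ell).
\end{gather*}
As a polynomial in $(\ell,h)$, $G$ has partial derivatives $\partial_hG=g$ and $G_\ell=g-\frac12f''(\ell)h^2$. We have
\begin{equation}\label{pointwise}
|g|\lesssim|h|^{k+1}+|\ell|^{k-1}h^2,\qquad|G|\lesssim h^r+|\ell|^{k-1}|h|^3,\qquad|G_\ell|\lesssim|h|^3(|\ell|+|h|)^{k-2}.
\end{equation}
The equation becomes
\[
h_t=-\partial_x(Lh+g+Vh-S),\qquad\ell_t+V\ell_x=-L\ell_x-S_x .
\]

\begin{de}
The mass and energy densities of $h$ are $\rho=h^2$ and $e=\frac12hLh+G$.
\end{de}

Write $\dot h=-\partial_x(Lh+g)$. A direct computation gives
\begin{align}
\rho_t+(V\rho)_x&=-2hLh_x-2(gh-G)_x+\p,\label{masslaw}\\
e_t+(Ve)_x&=\tfrac12(\dot hLh+hL\dot h)+g\dot h+\q+\q',\label{energylaw}\\
(u_1^2)_t+(Vu_1^2)_x&=-2u_1L\partial_xu_1+\p',\label{dyadiclaw}
\end{align}
where $u_1=P_1u$ and the sources are
\begin{align*}
\p&=2hS_x-V_xh^2-2G_\ell\ell_x,&
\q&=\tfrac12\big(S_xLh+hLS_x-h[L\partial_x,V]h\big)-G_\ell L\ell_x,\\
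\p'&=V_xu_1^2-2u_1\big(\partial_xP_1f(u)-V\partial_xu_1\big),&
\q'&=\tfrac12f''(\ell)h^2S_x+V_x(G-gh).
\end{align*}

\begin{prop}\label{source}
There is $\kappa_0\in(0,\frac18]$, depending only on $k$ and $\alpha$, with the following property. If $\Psi\in L^\infty$ has Fourier support in $[-\kappa_0,\kappa_0]$, then
\[
\Big|\int\Psi\p\Big|+\Big|\int\Psi\p'\Big|+\Big|\int\Psi\q\Big|+\Big|\int\Psi\q'\Big|\lesssim\|\Psi\|_\infty\,\eta^{\frac1k}\Lambda^{-1}\Q_* .
\]
\end{prop}

\subsection{The null structure}
Before proving the proposition, we isolate the cancellation on which it relies.

\begin{lem}\label{division}
Let $m\in C_c^\infty(\R^r\setminus\{0\})$ be symmetric and odd. Suppose that $m(\xi)=0$ whenever at most two coordinates of $\xi$ are nonzero. Then there are $c,\kappa>0$ such that, on $\{|\sum\xi_i|\leq\kappa\}$, $m$ is a finite sum of terms
\[
\xi_j(\xi_i^2-\xi_j^2)\,\widetilde m(\xi).
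\]
In each term $\widetilde m\in C_c^\infty$ is supported where $|\xi_i|,|\xi_n|\geq c$, for distinct indices $i,j,n$. The supports may be taken in any given neighborhood of $\operatorname{supp}m$.
\end{lem}
\begin{proof}
By compactness and a partition of unity, it suffices to argue near a point $\xi^0\neq0$ with $\sum\xi_i^0=0$. Put $\mathfrak n_{ij}=\xi_j(\xi_i^2-\xi_j^2)$. If $\xi_i^0\neq0=\xi_j^0$, then $\xi_j$ is a smooth multiple of $\mathfrak n_{ij}$ near $\xi^0$. If $\xi_i^0=-\xi_j^0\neq0$, the same is true of $\xi_i+\xi_j$.

Suppose that exactly two coordinates $\xi_i^0,\xi_n^0$ are nonzero. Since $m$ vanishes when all the other $\xi_j$ do, it is a combination of these $\xi_j$ with smooth coefficients. This has the required form.

Suppose next that at least three coordinates are nonzero, and that two of them, $\xi_i^0$ and $\xi_j^0$, have different absolute values. Then $\mathfrak n_{ij}(\xi^0)\neq0$, and we divide by $\mathfrak n_{ij}$.

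In the remaining case the nonzero coordinates have the same absolute value. There are at least four of them, and half are positive. Then $-\xi^0$ is a permutation of $\xi^0$. Being odd and symmetric, $m$ vanishes on the line $\R\xi^0$. This line is the common zero set of the linear forms $\xi_i+\xi_j$ with $\xi_i^0=-\xi_j^0\neq0$ and the forms $\xi_j$ with $\xi_j^0=0$. Hence $m$ is a combination of these forms with smooth coefficients. For each form, a third index $n$ with $\xi_n^0\neq0$ is available.
\end{proof}

\begin{proof}[Proof of Proposition \ref{source}]
We may assume $\|\Psi\|_\infty\leq1$.

\underline{Step 1}: \emph{The source $\q'$.} The frequencies of $S$ are at most $2r$. Since $4rc_0\leq1$,
\[
S=P_{\leq1}\big(f(u)-f(\ell)\big)-P_{>1}\big(f(\ell)-f(u_{\leq2c_0})\big).
\]
Note that $\ell-u_{\leq2c_0}=u_{>2c_0}-h$. By Bernstein's inequality, \eqref{rest}, \eqref{GN2} and $\|h\|_r^r\lesssim\Lambda$,
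\[
\|S_x\|_\infty\lesssim\|h\|_r^{r-1}+\big\|(|\ell|+|u_{\leq2c_0}|)^k(|h|+|u_{>2c_0}|)\big\|_2\lesssim\Q_*^{\frac12}.
\]
Using \eqref{pointwise} and $|h|^3\leq h^2+h^r$, we get
\[
\|\q'\|_1\lesssim\|\ell^{k-1}h\|_2\|h\|_2\|S_x\|_\infty+b\big(\|\ell^{k-1}h\|_2^2+\|h\|_r^r\big)\lesssim\eta^{\frac1k}\Lambda^{-1}\Q_* .
\]

The part $G_\ell L\partial_xu_{\leq1/4}$ of $\q$ obeys the same bound, by \eqref{pointwise} and \eqref{crude} with $N'=1$. We remove it from $\q$. Let $\mathfrak s(u)$ denote any one of $\p$, $\p'$ and the modified $\q$. Each is an $r$-linear expression in $u$. Put $u^\flat=u_{\leq K}$ and $u^\sharp=u_{>K}$.

\underline{Step 2}: \emph{The difference $\mathfrak s(u)-\mathfrak s(u^\flat)$.} Replacing $u$ by $u^\flat$ leaves $\ell$, $V$ and $u_1$ unchanged, and replaces $h$ by $h-u^\sharp$. The changes in $V_xh^2$ and in the terms containing $G_\ell$ are pointwise $O(d_K|u^\sharp|H(|\ell|+H)^{k-1})$. So \eqref{crude} applies to them.

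The changes in $S$ and in $P_1f(u)$ are $P_{\leq1}\mathcal E$ and $P_1\mathcal E$, where
\[
\mathcal E=f(u)-f(u^\flat)-Vu^\sharp=O\big(|u^\sharp|H(|\ell|+H)^{k-1}\big).
\]
Here we used that $Vu^\sharp$ has no frequencies below $K/2$. In the terms containing $S$, the part $u^\sharp$ of the outer factor $h$ does not contribute to the integral against $\Psi$, for the same reason. We move the operators from $\mathcal E$ to the other factors. The functions that result are
\[
\partial_xP_{\leq1}(\Psi h),\qquad\partial_xP_{\leq1}(\Psi Lh),\qquad\partial_xP_{\leq1}L(\Psi h),\qquad\partial_xP_1(\Psi u_1).
\]
In them $h$ may be replaced by $u_2+u_4$, and $\Psi h$ has no frequencies below $\frac12$. Each is therefore $O(d_K)$, and \eqref{crude} applies again.

There remains the change in $\int\Psi h[L\partial_x,V]h$. If one factor $h$ is replaced by $u^\sharp$, only frequencies above $K/2$ of the other factor contribute. So the change is a combination of terms $\int\Psi\varphi_1[L\partial_x,V]\varphi_2$ with $\varphi_i\in\{u_{>K/4},u_{>K}\}$. As a bilinear operator in $(V_x,L\varphi_2)$, the commutator has symbol
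\[
(1+\alpha)\int_0^1|1+t\kappa/\xi|^\alpha\,dt,\qquad|\kappa|\leq2k,\quad|\xi|\geq K/4.
\]
This is a constant plus a symbol of order $-1$ in $\xi$, smooth in $\kappa$. Its kernel may thus be taken to be a rapidly decreasing finite measure. The term is bounded by a corresponding average of $\|\ell_x\tau_z\varphi_1\|_2\|\ell^{k-1}\tau_{z'}L\varphi_2\|_2$. We conclude by \eqref{der} and \eqref{rest}.

\underline{Step 3}: \emph{The term $\mathfrak s(u^\flat)$.} Let $m(\xi_1,\dots,\xi_r)$ be its symmetrized symbol, multiplied by $\chi(8\sum\xi_i)$. We check the hypotheses of Lemma \ref{division}.

The symbol is supported in $|\xi_i|\leq2K$. It vanishes near the origin, because every term has a factor $h$ or $u_1$. It is smooth, because on its support $L$ acts only at frequencies bounded away from zero. It is odd, because every term contains exactly one derivative $\partial_x$ and otherwise only even multipliers.

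Finally, $m$ vanishes when at most two frequencies are nonzero. Indeed, $G_\ell$ contains three factors $h$. The symbols of $V_x$ and $[L\partial_x,V]$ vanish when all the frequencies in $V$ are zero, and these expressions come with two factors $h$ or $u_1$. The symmetrized symbols of $S$ and of $\partial_xP_1f(u)-V\partial_xu_1$ vanish when at most one of their frequencies is nonzero, and these expressions come with one factor $h$ or $u_1$.

We now fix $c_0$ and $\kappa_0$ so that $4c_0\leq c$ and $\kappa_0\leq\kappa$ for each of the three symbols. Take the functions $\widetilde m$ supported in $|\xi_i|\leq4K$, and write each as the Fourier transform of a Schwartz function. Then $|\int\Psi\mathfrak s(u^\flat)|$ is bounded by an average, with Schwartz weight in the translation parameters, of
\[
\|v_{xx}\tilde v_x-v\tilde v_{xxx}\|_2\,\Big\|u_{>2c_0}\prod_{i=1}^{k-1}\tau_{z_i}u_{\leq4K}\Big\|_2 ,
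\]
with $v,\tilde v$ as in \eqref{null}. By \eqref{null}, H\"older's inequality and \eqref{rest}, this average is $O(\eta\Lambda^{-1}\Q_*)$.
\end{proof}

\section{Monotonicity formula}\label{sec6}
For $R\geq\kappa_0^{-1}$, define the localized interaction functional
\[
Z(t)=\iint\psi_R(y-x)\rho(t,x)e(t,y)\,dx\,dy .
\]
Set
\[
\Phi=\psi_R*\rho,\qquad\Psi=\psi_R*e,\qquad w=\theta_R*\rho,\qquad w_2=\theta_R*(hLh).
\]
By \eqref{std} and Lemma \ref{frame},
\begin{equation}\label{sizes}
\|w\|_\infty\lesssim1,\qquad\|w_2\|_\infty\lesssim\Lambda,\qquad\|\Phi\|_\infty+\|\Psi\|_\infty\lesssim R\Lambda,\qquad|Z|\lesssim R\Lambda\|h\|_2^2 .
\end{equation}

\begin{teo}[Frequency-localized monotonicity formula]\label{mono}
There are $R,\eta_0,c,C>0$, depending only on $k$, $\alpha$ and $A$, such that in every frame
\[
Z'(t)\geq c\,\Q-C\eta^{\frac1k}\Q_*\qquad\text{whenever }\eta\leq\eta_0 .
\]
\end{teo}
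\begin{proof}
In this proof $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm $\|\cdot\|_{(1/R)}$ and its inner product. Dependence of constants on $R$ is indicated explicitly. Let
\[
U=h\otimes Lh-Lh\otimes h,\qquad B=h\otimes g-g\otimes h,
\]
so that $\Q\lesssim\|U\|^2\lesssim_R\Q$. We call a quantity \emph{acceptable} if its absolute value is at most
\[
CR^{-\alpha}\Q+C_R\,\eta^{\frac1k}\big(\Q_*+\|B\|^2\big).
\]
We shall use repeatedly that, by \eqref{GN2} and \eqref{rest},
\begin{equation}\label{two}
\Lambda\|h\|_r^r\lesssim\Q,\qquad\big(\|\ell^{k-1}\tau_zh\|_2+\|\ell^{k-1}\tau_zLh\|_2\big)\|h\|_8^4\lesssim\jb z^5\eta\,\Q_* .
\end{equation}

\underline{Step 1}: \emph{The identity.} We have $Z'=\int\Phi e_t-\int\Psi\rho_t$. Insert \eqref{masslaw} and \eqref{energylaw}, and integrate by parts. This gives
\[
Z'=Z_{\rm lin}+Z_{\rm nl}+Z_{\rm tr}+\int\Phi(\q+\q')-\int\Psi\p .
\]
Here $Z_{\rm lin}$ is the derivative of $Z_4:=\frac12\int\Phi\,hLh$ along the linear flow $h_t=-Lh_x$, and
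\begin{align*}
Z_{\rm nl}&=\frac12\int wgLh+\frac12\int g[L\partial_x,\Phi]h+\frac12\int wg^2-\int h[L\partial_x,\psi_R*G]h-\int(w_2+2\theta_R*G)(gh-G),\\
Z_{\rm tr}&=\iint\theta_R(y-x)\big(V(y)-V(x)\big)\rho(x)e(y)\,dx\,dy .
\end{align*}
The source terms are acceptable by Proposition \ref{source} and \eqref{sizes}.

\underline{Step 2}: \emph{The linear part.} We claim that, for large $R$,
\begin{equation}\label{linear}
Z_{\rm lin}\geq(1-CR^{-1})\tfrac{1+\alpha}4\|U\|^2 .
\end{equation}
Put
\[
\Upsilon=\overline{h_+}\otimes h_+,\qquad U_{-+}=(L_y-L_x)\Upsilon,\qquad U_{++}=(L_y-L_x)(h_+\otimes h_+).
\]
The weights $\psi_R$ and $\theta_R$ have frequencies at most $1/R$, while $h_+$ has frequencies at least $1$. Therefore
\[
Z_4=\Re\iint\psi_R(y-x)\overline\Upsilon\,U_{-+},\qquad\|U\|^2=2\|U_{-+}\|^2+2\|U_{++}\|^2 .
\]
With $\zeta=\Im(\overline{h_+}Lh_+)$, one has $|U_{-+}|^2-|U_{++}|^2=4\zeta\otimes\zeta$. Since $\widehat\theta\geq0$, it follows that $\|U\|^2\leq4\|U_{-+}\|^2$.

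Denote the frequencies of $\Upsilon$ by $(-\xi_1,\xi_2)$, with $\xi_1,\xi_2\geq1$. Under the linear flow this mode has the phase $e^{-it(\xi_2^{1+\alpha}-\xi_1^{1+\alpha})}$. The mode $\kappa$ of $\psi_R(y-x)$ shifts both $\xi_1$ and $\xi_2$ by $\kappa$. Set
\[
\Delta_\kappa=(\xi_2+\kappa)^\alpha-(\xi_1+\kappa)^\alpha .
\]
As quadratic forms in $\widehat\Upsilon$, the quantities $Z_{\rm lin}$ and $\|U_{-+}\|^2$ then have the kernels
\[
(1+\alpha)\,\widehat{\theta_R}(\kappa)\,\frac{\Delta_0+\Delta_\kappa}2\int_0^1\Delta_{t\kappa}\,dt\qquad\text{and}\qquad\widehat{\theta_R}(\kappa)\,\Delta_0\Delta_\kappa .
\]
Now $\Delta_\kappa=(\xi_2-\xi_1)\Gamma(\xi_1+\kappa,\xi_2+\kappa)$, where $\Gamma(\xi_1,\xi_2)=\alpha\int_0^1(t\xi_1+(1-t)\xi_2)^{\alpha-1}dt$. We have $|\partial^j\Gamma|\lesssim_j\Gamma$ for $\xi_1,\xi_2\geq\frac14$. The factor $(\xi_2-\xi_1)^2$ cancels in the quotient of the two kernels. The quotient is thus $1+\alpha+\kappa\,m(\kappa,\xi_1,\xi_2)$, where all derivatives of $m$ are bounded.

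Cut $m$ off smoothly to $|\kappa|\leq\frac14$ and $\xi_i\geq\frac12$, and write it as $\int e^{-i\kappa z}m_z(\xi_1,\xi_2)\,dz$. The derivatives of $m_z$ are $O(\jb z^{-30})$. The factor $\kappa$ turns $\theta_R$ into $\theta_R'$. By \eqref{slow} and Lemma \ref{weight}(a),
\[
Z_{\rm lin}=\big(1+\alpha+O(R^{-1})\big)\|U_{-+}\|^2,
\]
and \eqref{linear} follows.

\underline{Step 3}: \emph{The nonlinear part.} Apply \eqref{comm1} to the two commutators in $Z_{\rm nl}$. By \eqref{pointwise} and H\"older's inequality, the errors are at most
\[
CR^{-1}\|h\|_2^2\|h\|_r^r+C_R\|\ell^{k-1}h\|_2\|h\|_8^4 .
\]
This is acceptable by \eqref{two}. What remains of $Z_{\rm nl}$ is
\[
\Big(1+\frac\alpha2\Big)\int wgLh-\int w_2(gh+\alpha G)+\frac12\int wg^2-2\int(\theta_R*G)(gh-G).
\]
Expanding $U$ and $B$, we find
\begin{equation}\label{ident}
\int wgLh=\frac12(U,B)+\int w_2\,gh,\qquad\int wg^2=\frac12\|B\|^2+\int(\theta_R*(gh))\,gh .
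\end{equation}
Split $1+\frac\alpha2=(1+\frac\alpha r)+\frac{\alpha k}{2r}$, and use the first identity only for the first summand. With $\Pi=gh-2G$, the remainder of $Z_{\rm nl}$ becomes
\begin{equation}\label{nl}
\frac12\Big(1+\frac\alpha r\Big)(U,B)+\frac14\|B\|^2+\frac12\int(\theta_R*\Pi)\Pi+\frac{\alpha k}{2r}\int wgLh+\frac\alpha r\int w_2(gh-rG).
\end{equation}
The third term is nonnegative because $\widehat\theta\geq0$. In the fourth, write $g=f(h)+g_1$. By \eqref{std},
\[
\int wgLh\geq\int F(h)Lw+(U,h\otimes g_1)+\int w_2\,g_1h .
\]
The first term on the right is $O(R^{-\alpha}\|h\|_2^2\|h\|_r^r)$, which is acceptable.

By Young's inequality,
\[
|gh-rG|+|g_1h|\lesssim|\ell||h|^{r-1}+|\ell|^{k-1}|h|^3\lesssim R^{-1}h^r+C_R|\ell|^{k-1}|h|^3 .
\]
We have $\int|w_2|h^r\lesssim\Lambda\|h\|_r^r$ and
\[
\int|w_2||\ell|^{k-1}|h|^3\leq\|h\|_8^4\int\theta_R(z)\|\ell^{k-1}\tau_zLh\|_2\,dz .
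\]
By \eqref{two}, both terms containing $w_2$ are acceptable.

To treat $(U,h\otimes g_1)$, take $\eta_0$ so small that $\|\ell\|_\infty\ll1$. Considering $|h|\leq1$ and $|h|\geq1$ separately, we get
\[
|g_1|\lesssim b\big(|g|+|h|^{r/2}\big)+|\ell|^{k-1}|h| .
\]
Moreover $\|gh\|_1\lesssim\|h\|_r^r+\|\ell^{k-1}h\|_2\|h\|_4^2\lesssim\Q_*^{1/2}$, because $\|h\|_r^{2r}\lesssim\Lambda\cdot\Lambda^{-1}\Q$. The second identity in \eqref{ident} now gives
\[
\|h\otimes g_1\|^2=\int wg_1^2\lesssim\eta^{\frac2k}\big(\|B\|^2+\Q_*\big).
\]
So $(U,h\otimes g_1)$ is acceptable.

\underline{Step 4}: \emph{The transport part.} Since $\|V\|_\infty\lesssim b^k\lesssim\eta$, the contribution of $G$ to $Z_{\rm tr}$ is acceptable by \eqref{pointwise} and \eqref{two}. For the contribution of $hLh$, write $x=y+z$ and use
\[
|V(y)-V(x)|\lesssim\int_{|z'|\leq|z|}|\ell^{k-1}\ell_x|(y+z')\,dz' .
\]
By H\"older's inequality with exponents $2$, $6$ and $3$, this contribution is at most a constant times
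\[
\int\theta_R(z)\int_{|z'|\leq|z|}\|\ell^{k-1}\tau_{z'}Lh\|_2\,\|\ell_x^3\tau_{z'}h\|_2^{\frac13}\,\|h\|_8^{\frac83}\,dz'\,dz\lesssim\eta\,\Q_*\int\theta_R(z)\jb z^{\frac{23}3}dz .
\]
Here we used \eqref{rest}, \eqref{der} and \eqref{GN2}. The last integral is finite, so $Z_{\rm tr}$ is acceptable.

\underline{Step 5}: \emph{Conclusion.} By \eqref{linear} and \eqref{nl}, up to acceptable terms,
\[
4Z'\geq(1-CR^{-1})(1+\alpha)\|U\|^2+2\Big(1+\frac\alpha r\Big)(U,B)+\|B\|^2 .
\]
Since $(1+\frac\alpha r)^2<1+\alpha$, the right side is at least $c(\Q+\|B\|^2)$, with $c$ independent of large $R$. We fix $R$ so large that the errors $CR^{-\alpha}\Q$ are absorbed. We then fix $\eta_0$ so small that $C_R\eta^{1/k}\|B\|^2$ is absorbed.
\end{proof}

\section{Rigidity}\label{sec7}
We return to the original variables. Take $\Psi=1$ in Proposition \ref{source}, and integrate \eqref{masslaw} and \eqref{dyadiclaw}. In view of \eqref{dictionary}, for all $t,t_0\in J$,
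\begin{equation}\label{P1}
|y_N(t)-y_N(t_0)|+N^{2s_c}\big|\|u_N(t)\|_2^2-\|u_N(t_0)\|_2^2\big|\lesssim\eta_N(J)^{\frac1k}X_N^*(J).
\end{equation}
Next integrate the inequality of Theorem \ref{mono}, and use \eqref{sizes} and \eqref{P1}. For any $t_0\in J$ we get
\begin{equation}\label{P2}
X_N(J)\lesssim y_N(t_0)+\eta_N(J)^{\frac1k}X_N^*(J),\qquad\text{provided }\eta_N(J)\leq\eta_0 .
\end{equation}
Suppose that $X_M(J)\leq\varepsilon$ for all $M\leq N$. Then \eqref{Xstar} and \eqref{P1}, applied at every $M\leq N$, give
\begin{equation}\label{P3}
X_N^*(J)\lesssim\varepsilon,\qquad\eta_N(J)\leq\eta_N(t_0)+C\varepsilon .
\end{equation}

\subsection{The spacetime bound}
\begin{de}
An interval $J$ is \emph{$\varepsilon$-quiet} if $X_N(J)\leq\varepsilon/C_0$ for all $N$. If $J$ is not $\varepsilon$-quiet, $N(J)$ denotes the smallest $N$ with $X_N(J)>\varepsilon/C_0$. It exists by Lemma \ref{basic}.
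\end{de}

\begin{lem}\label{lowest}
There is $\varepsilon_0(A)>0$ with the following property. If $\varepsilon\leq\varepsilon_0$ and $J$ is not $\varepsilon$-quiet, then $X_{N(J)}(J)\leq\varepsilon$ and
\[
\eta_{N(J)}(t)>\varepsilon^2\qquad\text{for every }t\in J .
\]
\end{lem}
\begin{proof}
Let $N=N(J)$. By minimality and Lemma \ref{basic}, $X_M(J)\leq\varepsilon$ for all $M\leq N$. Suppose that $\eta_N(t_0)\leq\varepsilon^2$ for some $t_0\in J$. Then $y_N(t_0)\leq\varepsilon^2$, and $\eta_N(J)\lesssim\varepsilon$ by \eqref{P3}. For small $\varepsilon$, \eqref{P2} gives $X_N(J)\lesssim\varepsilon^2+\varepsilon^{1+1/k}$. This contradicts $X_N(J)>\varepsilon/C_0$ if $\varepsilon_0$ is small.
\end{proof}

\begin{prop}\label{partition}
For $0<\varepsilon\leq\varepsilon_0$, every compact interval $J\subset I$ can be divided into at most $\exp(C(A)\varepsilon^{-2})$ intervals that are $\varepsilon$-quiet.
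\end{prop}
\begin{proof}
If $J$ is not $\varepsilon$-quiet, divide it into $C_0$ intervals on which $X_{N(J)}$ takes the same value. On each piece $J'$ we have $X_M(J')\leq\varepsilon/C_0$ for all $M\leq N(J)$. So either $J'$ is $\varepsilon$-quiet or $N(J')>N(J)$. Repeat the procedure on the pieces that are not $\varepsilon$-quiet.

Let $J_1\supset\dots\supset J_n$ be a chain of successive pieces, none of them $\varepsilon$-quiet, and let $t\in J_n$. The frequencies $N(J_i)$ are distinct. By Lemma \ref{lowest} and \eqref{Xstar},
\[
n\varepsilon^2\leq\sum_{i=1}^n\eta_{N(J_i)}(t)\lesssim1 .
\]
Hence the procedure stops after $O(\varepsilon^{-2})$ generations.
\end{proof}

In particular,
\begin{equation}\label{Xbound}
\sup_{J\subset I}\,\sup_NX_N(J)\leq C(A).
\end{equation}

\subsection{Persistence of regularity}
To propagate high Sobolev norms, we need a bound on the low-high interactions that is linear in the mass of the high frequency. Set
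\[
Y_N=\sup_{t\in J}\|u_N(t)\|_2^2+N^{-2s_c}\eta_N(J)^{\frac1k}X_N^*(J).
\]

\begin{lem}\label{transversal}
If $\lambda$ is small enough and $M\leq\lambda N/c_0$, then
\[
\int_J\|u_M\otimes u_N\|_{(M)}^2\,dt\lesssim M^{-1}N^{-\alpha}Y_MY_N .
\]
\end{lem}
\begin{proof}
Fix $R_1>\max(R_0,\kappa_0^{-1})$, and let $\psi$ be the odd primitive of $\theta(M\cdot/R_1)$. Then $|\psi|\lesssim M^{-1}$. Consider
\[
\mathcal Z=\iint\psi(y-x)u_M^2(x)u_N^2(y),\qquad\mathcal I=\iint\psi'(y-x)u_M^2(x)u_N^2(y)\sim\|u_M\otimes u_N\|_{(M)}^2 .
\]
Differentiate $\mathcal Z$ using \eqref{dyadiclaw} in the frames $N$ and $M$.

By \eqref{comm2}, the dispersion of $u_N$ contributes at least $c_1N^\alpha\mathcal I$. The transport term of $u_N$ is nonnegative, since $V\geq0$. The dispersion and the transport term of $u_M$ contribute at least $-C_1M^\alpha\mathcal I$. This follows from \eqref{comm2} and from $\|u_{\leq M}\|_\infty^k\lesssim M^\alpha\|u\|_{\dot H^{s_c}}^k$. The constants $c_1$ and $C_1$ do not depend on $\lambda$. We fix $\lambda$ so that $C_1(\lambda/c_0)^\alpha\leq c_1/2$.

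By Proposition \ref{source}, the time integral of the source terms is $O(M^{-1}Y_MY_N)$. So is $\mathcal Z$ itself. Integrating over $J$ proves the lemma.
\end{proof}

Call a sequence $(\omega_N)_{N\geq1}$ \emph{admissible} if $\omega_1=1$ and $2^{(\nu+1)/2}\leq\omega_{2N}/\omega_N\leq2^{s+1}$. For such a sequence, put
\[
\|\varphi\|_\omega^2=\sum_{N\geq1}\omega_N^2N^{2s_c}\|\varphi_N\|_2^2 .
\]

\begin{prop}\label{persist}
There is $\varepsilon=\varepsilon(A,s)\in(0,\varepsilon_0]$ with the following property. If $J$ is $\varepsilon$-quiet, $t_0\in J$, $\omega$ is admissible and $\|u(t_0)\|_\omega<\infty$, then
\[
\sup_{t\in J}\|u(t)\|_\omega\leq C\big(A,s,\|u(t_0)\|_\omega\big).
\]
\end{prop}
\begin{proof}
Let $\mathsf z_N^2=N^{2s_c}Y_N+X_N(J)$. By \eqref{P3}, $\mathsf z_N\lesssim1$ for all $N$. We also have $\eta_N(t_0)\lesssim N^{-2\delta}(1+\|u(t_0)\|_\omega^2)$ for $N\geq1$. So there is $N_1\geq1$, depending only on $A$, $\varepsilon$ and $\|u(t_0)\|_\omega$, such that $\eta_N(J)\lesssim\varepsilon$ for $N\geq N_1$. For these $N$ and small $\varepsilon$, \eqref{P1} and \eqref{P2} give
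\[
\mathsf z_N^2\lesssim y_{N/4}(t_0)+\varepsilon^{\frac1k}X_N^*(J).
\]

Let $M\leq\lambda N$. By Lemma \ref{weight}(a), Lemma \ref{transversal} and $Y_M\lesssim M^{-2s_c}$,
\[
\int_J\|u_M\otimes Lu_{>c_0N}\|_{(M)}^2\,dt\lesssim M^{-\gamma}\Big(\sum_{N'>c_0N}N'^{\frac\nu2}\mathsf z_{N'}\Big)^2 .
\]
Insert this in the definition of $X_N^*$, recalling that $\beta>\gamma$ and $\mu_N=N^{\gamma-\nu}$. For $N\geq N_1$ we obtain
\begin{equation}\label{recursion}
\mathsf z_N\lesssim y_{N/4}(t_0)^{\frac12}+\varepsilon^{\frac1{2k}}\Big(\mathsf z_{\lambda N/2}+\sum_{N'>c_0N}\Big(\frac{N'}N\Big)^{\frac\nu2}\mathsf z_{N'}\Big).
\end{equation}

Multiply \eqref{recursion} by $\omega_N$ and take the $\ell^2$ norm over $N\geq N_1$. The terms on the right with index below $N_1$ contribute at most $C(A,s,N_1)$. For $N'\geq N$ we have $(N'/N)^{\nu/2}\omega_N/\omega_{N'}\leq(N/N')^{1/2}$. By Schur's test, the quantity $\Sigma=(\sum_{N\geq N_1}\omega_N^2\mathsf z_N^2)^{1/2}$ satisfies
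\[
\Sigma\leq C\big(A,s,N_1,\|u(t_0)\|_\omega\big)+C(A,s)\,\varepsilon^{\frac1{2k}}\Sigma .
\]
For small $\varepsilon$ this proves the claim, provided that $\Sigma<\infty$.

To remove this proviso, note that $u\in C(J;H^2)$, and bound the weight $\theta$ by a constant. For large $N$ this gives $\Q_N^*=O(N^{2\alpha-4-\beta})$, and so $\mathsf z_N=O(N^{-1-\nu/2})$. Thus $\Sigma<\infty$ if $\omega_{2N}/\omega_N=2^{(\nu+1)/2}$ for all $N$ beyond some $N_2$. We modify $\omega$ in this way beyond $N_2$, which does not increase it, and let $N_2\to\infty$.
\end{proof}

\subsection{Closure}
\begin{proof}[Proof of Theorem \ref{main}]
Since $u_0\in H^s$, we can choose a nondecreasing sequence $a_N\to\infty$ with $a_1=1$, $a_{2N}\leq2a_N$ and $\sum_{N\geq1}a_N^2N^{2s}\|P_Nu_0\|_2^2<\infty$. The sequence $\omega_N=a_NN^{s-s_c}$ is admissible.

Let $J\subset I$ be compact and contain $0$. Divide it as in Proposition \ref{partition}, with $\varepsilon$ from Proposition \ref{persist}. The number of pieces is bounded independently of $J$. Applying Proposition \ref{persist} to one piece after another, we get
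\begin{equation}\label{tight}
\sup_{t\in I}\sum_{N\geq1}a_N^2N^{2s}\|u_N(t)\|_2^2<\infty .
\end{equation}
Hence $u$ is bounded in $H^s$, and $I=\R$ by Theorem \ref{lwp}.

Integrating the first bound in \eqref{GN2} in the frame $N$ gives $N^\gamma\iint_{J\times\R}|u_{>N}|^r\lesssim X_N(J)$. So \eqref{mainbound} follows from \eqref{Xbound}. If $\alpha=\frac k{k+2}$, a dyadic rescaling \eqref{scale} makes the mass at most $1$. It changes neither the energy nor the left side of \eqref{mainbound}. The constant then depends only on $k$ and the energy.

It remains to prove scattering. We first bound the low frequencies. By conservation of mass, $y_N\leq\eta_N\lesssim N^{2s_c}$. Let $N_0$ be small. For $N\leq N_0$, \eqref{P2} and \eqref{Xstar} give
\[
N^{-2s_c}X_N(J)\lesssim1+N_0^{2s_c/k}\sup_{M\leq N_0}M^{-2s_c}X_M(J).
\]
The supremum is finite by Lemma \ref{basic}. If $N_0$ is small enough, we conclude that $X_N(J)\lesssim N^{2s_c}$ for $N\leq N_0$, uniformly in $J$. By \eqref{GN1},
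\[
\iint_{\R\times\R}|u_N|^r\,dx\,dt\lesssim N^{\frac k2-2\alpha-1}\qquad(N\leq N_0).
\]
The exponent is positive. Together with \eqref{mainbound}, this shows that $u\in L^r(\R^2)$. Since $u$ is bounded and $\frac65(k+1)\geq r$, it follows that $f(u)\in L^{6/5}(\R^2)$.

We now use the Strichartz estimate of Kenig, Ponce and Vega \cite{KPV},
\[
\|D^{\frac{\alpha-1}6}e^{-tL\partial_x}\varphi\|_{L^6(\R^2)}\lesssim\|\varphi\|_2 .
\]
Let $\tilde u(t)=e^{tL\partial_x}u(t)$. By Duhamel's formula and the dual of this estimate,
\[
\|P_{\leq N}(\tilde u(t_2)-\tilde u(t_1))\|_2\lesssim N^{1+\frac{1-\alpha}6}\|f(u)\|_{L^{6/5}([t_1,t_2]\times\R)} .
\]
So $P_{\leq N}\tilde u(t)$ converges in $H^s$ as $t\to\pm\infty$, for each $N$. By \eqref{tight}, $\|P_{>N}\tilde u(t)\|_{H^s}=O(a_N^{-1})$ uniformly in $t$. Therefore $\tilde u(t)$ converges in $H^s$ to limits $u_0^\pm$ as $t\to\pm\infty$.
\end{proof}

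\end{document}
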